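# How knotted must a complete graph be?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v$ be a finite type invariant of knots or links, of order exactly $k\ge1$. We prove that every embedding of $K_n$ in $\mathbb R^3$ contains a knot or link with $|v|\ge cn^{3k/2}$, and that this is best possible up to the constant. In particular, the numbers of vertices needed to force linking number $p$, or Conway coefficient $|a_2|\ge m$, are $\Theta(p^{2/3})$ and $\Theta(m^{1/3})$. This answers two questions of Flapan up to constant factors. We also prove that in every embedding of $K_n$, each knot type accounts for at most a proportion $C\exp(-cn^{1/25})$ of the Hamiltonian cycles. This implies the Frisch–Wasserman–Delbrück conjecture for uniform random polygons.

## 1. Introduction

Embeddings are piecewise linear, and links are oriented and ordered. A link *in* an embedded graph is a union of disjoint cycles. The letters $c,C$ denote positive constants that may change from line to line.

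### What was known

Conway and Gordon [CG] and Sachs [Sa] proved that every embedding of $K_6$ contains a nontrivial link. Conway and Gordon also proved that every embedding of $K_7$ contains a nontrivial knot. There are two basic quantitative questions about larger complete graphs.

*How complicated are the forced knots and links?* Let $\varphi(p)$ be the least $n$ such that every embedding of $K_n$ contains a two-component link with $|\mathrm{lk}|\ge p$. Define $\psi(m)$ likewise for knots with $|a_2|\ge m$. Flapan [F] proved $\varphi(p)=O(p^2)$ and $\psi(m)=O(m)$, and asked for the two functions. The best known orders of growth are those of Shirai and Taniyama [ST]:
$$\varphi(p)=O(p),\qquad \psi(m)=O(m^{1/2}).$$
The summation formulas of Morishita and Nikkuni [MN1, MN2] give bounds of the same orders. In the other direction I know only $\varphi(p)=\Omega(p^{1/2})$ and $\psi(m)=\Omega(m^{1/4})$, which come from counting crossings.

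*How many cycles must be knotted?* The known bounds [BBFHL, H] show that a small constant proportion of the Hamiltonian cycles are knotted. For example, [BBFHL] gives $1/2520$.

This second question is related to the Frisch–Wasserman–Delbrück conjecture, which says that a long random closed curve is knotted with probability tending to 1. For random walk models the conjecture is proved by finding small connected summands [SW, DPS]. Such summands are not expected when the edges are as long as the diameter of the curve. Among models of that kind, the conjecture is known for petal diagrams, with rate $O(n^{-1/10})$ [EHLN], and for grid diagrams [W]. For Millett's model [M], whose vertices are independent uniform points in a cube, it is stated as open in [EHLN], and I know of no later proof.

### New results

**Theorem A.** *Let $v$ be a real-valued finite type invariant of $r$-component links, of order exactly $k\ge1$. There are $c,C>0$, depending only on $v$, such that the following hold.*

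1. *For all large $n$, every embedding of $K_n$ contains an $r$-component link $L$ with $|v(L)|\ge cn^{3k/2}$.*
2. *For every $n$ there is an embedding of $K_n$, independent of $v$, in which every $r$-component link satisfies $|v(L)|\le Cn^{3k/2}$.*

The linking number has order 1 and $a_2$ has order 2. Hence
$$\varphi(p)=\Theta(p^{2/3}),\qquad \psi(m)=\Theta(m^{1/3}).$$

**Theorem B.** *There are absolute constants $c,C>0$ such that, for every embedding of $K_n$ and every knot type $K$, the proportion of Hamiltonian cycles of type $K$ is at most $C\exp(-cn^{1/25})$.*

So in every embedding almost all Hamiltonian cycles are knotted, and they realize superpolynomially many knot types.

**Corollary C.** *Let $X_1,\dots,X_n$ be exchangeable random points of $\mathbb R^3$, almost surely with no four coplanar; for example, independent uniform points in a cube. The closed polygon $X_1\cdots X_n$ has any given knot type with probability at most $C\exp(-cn^{1/25})$. The same bound holds for random $n\times n$ grid diagrams of knots.*

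The method also answers a question of Flapan, Mellor and Naimi [FMN, §2], who asked about the case of complete $H$ in the next statement.

**Theorem D.** *Let $H$ be a graph on $\{1,\dots,r\}$. Every embedding of a sufficiently large complete graph contains a link $L_1\cup\dots\cup L_r$ in which $\mathrm{lk}(L_i,L_j)$ is odd exactly when $ij$ is an edge of $H$.*

I have not optimized the constants or the exponent $1/25$. The exact values of $\varphi$ and $\psi$ remain open, as does exponential decay in Theorem B.

Section 2 turns finite type invariants into polynomials whose leading terms depend only on linking numbers. Section 3 shows that these linking numbers form matrices of large rank in every embedding. Sections 4 and 6 use these two facts over $\mathbb R$ and $\mathbb F_2$ respectively. Section 5 proves Theorem A(2) and is independent of the rest.

## 2. Switches

We use the standard theory of finite type invariants [BN1, O]. An invariant $v$ of order at most $k$ has a weight system $w$. For a diagram $D$ with $k$ chords on $r$ circles, $w(D)$ is the value of $v$ on any singular link with chord diagram $D$. The order is exactly $k$ when $w\neq0$.

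### 2.1 The switching formula

A *bracelet* is a link with disjoint arcs $P_1^0,\dots,P_m^0$ on it, together with alternative arcs $P_1^1,\dots,P_m^1$. The arc $P_i^1$ has the same initial and final points as $P_i^0$ and is otherwise disjoint from everything else. The 1-cycle $A_i=P_i^1-P_i^0$ is the $i$th *ring*. For $x\in\{0,1\}^m$, let $L_x$ be the link that uses the arcs $P_i^{x_i}$.

The degree bound in the next lemma goes back to Goussarov [G]; see also [BN2]. For $v=a_2$ the formula is that of Taniyama and Yasuhara [TY], which was used in [F].

**Lemma 1.** *Let $v$ have order at most $k$, and let $P$ be the multilinear polynomial with $P(x)=v(L_x)$ on $\{0,1\}^m$. Then $\deg P\le2k$. For $|I|=2k$, the coefficient of $\prod_{i\in I}x_i$ is*
$$\sum_{\mu}w(D_\mu)\prod_{\{i,j\}\in\mu}\mathrm{lk}(A_i,A_j).\tag{1}$$
*Here $\mu$ runs over the perfect matchings of $I$, and $D_\mu$ has a chord from $P_i^0$ to $P_j^0$ for each $\{i,j\}\in\mu$.*

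*Proof.* Allow a bracelet $\mathcal B$ with $m$ rings to have $\ell$ double points away from its rings. Put
$$F(\mathcal B)=\sum_x(-1)^{m-|x|}v(L_x).$$
If $m=2(k-\ell)$, let $G(\mathcal B)$ be the sum (1) over matchings of all the rings, where $D_\mu$ also includes the chords of the double points. If $m>2(k-\ell)$, put $G(\mathcal B)=0$.

We prove $F=G$ whenever $m\ge2(k-\ell)$, by downward induction on $\ell$. The lemma is the case $\ell=0$, applied to the bracelet that retains only the rings in $I$.

The claim is immediate if $\ell>k$, or if $\ell=k$ and $m=0$. So let $\ell\le k$ and $m\ge1$, and change a crossing from negative to positive. If the two strands are the two sides of one ring, neither $F$ nor $G$ changes.

Otherwise $F$ changes by $\pm F(\mathcal B')$. Here $\mathcal B'$ has a new double point, and each ring involved in the crossing has been replaced by the side involved. By induction, $F(\mathcal B')=0$ unless $m=2(k-\ell)$ and the strands lie on $P_i^\alpha$ and $P_j^\beta$ with $i\ne j$. Outside this case $G$ does not change either. In this case $F$ changes by $(-1)^{\alpha+\beta}G(\mathcal B')$. So does $G$, because $\mathrm{lk}(A_i,A_j)$ changes by $(-1)^{\alpha+\beta}$.

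Thus $F-G$ is invariant under crossing changes. Crossing changes make $P_1^1$ a parallel copy of $P_1^0$, and then $F=G=0$. ∎

### 2.2 Frames

We prove Theorems A(1), B and D more generally for directed cycles in an embedded *complete digraph*, which has a separate edge $ab$ for every ordered pair of distinct vertices. An embedding of $K_n$ gives one by doubling each edge.

A *switch* is a sequence $(a,b,b',z)$ of four distinct vertices. It has two paths, $P^0=abb'z$ and $P^1=ab'bz$, and a ring $P^1-P^0$. The linking number of two vertex-disjoint switches means that of their rings.

Disjoint switches whose paths $P^0$ lie on a link give a bracelet after a small push of the interior of each $P^1$. This push changes neither the link types $L_x$ nor the linking numbers of the rings.

Let $D$ be a diagram with $N$ chords on $r$ circles. Write $\gamma',\gamma''$ for the ends of a chord $\gamma$. A *$(D,m)$-frame* consists of $r$ disjoint directed cycles carrying a *group* of $m$ consecutive switches for each chord end. All $2Nm$ switches are disjoint, and the groups are arranged along the cycles as the chord ends are in $D$.

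Let $\Lambda_\gamma$ be the $m\times m$ matrix of linking numbers between the groups $\gamma'$ and $\gamma''$. For vectors $y,z$ supported on two different groups, put
$$\langle y,z\rangle=\sum_{i,j}y_iz_j\,\mathrm{lk}(A_i,A_j).$$
Take one vector $y_g$ supported on each group $g$. We call this family *adapted* if $\langle y_g,y_h\rangle=0$ whenever $g$ and $h$ belong to different chords. We then write $\lambda_\gamma=\langle y_{\gamma'},y_{\gamma''}\rangle$.

**Lemma 2.** *Work over $\mathbb R$, or over $\mathbb F_2$ if $v$ is integer-valued. Let $P$ be the polynomial of Lemma 1 for a frame, and let $(y_g)$ be adapted. For any $x^0$, the polynomial $P(x^0+\sum_g\xi_gy_g)$ has degree at most $2k$ in $\xi$. Its squarefree terms of degree $2k$ are*
$$\sum_{|S|=k}w(D_S)\prod_{\gamma\in S}\lambda_\gamma\,\xi_{\gamma'}\xi_{\gamma''},$$
*where $D_S$ is the subdiagram of $D$ with chord set $S$.*

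*Proof.* A squarefree term of degree $2k$ comes from monomials of $P$ that have one variable in each of $2k$ different groups. By (1), its coefficient is $\sum_\mu w(D_\mu)\prod_{\{g,h\}\in\mu}\langle y_g,y_h\rangle$, summed over matchings of those groups. Only a matching made of chords of $D$ can contribute. ∎

## 3. Linking matrices have large rank

In this section cycles and linking numbers are taken modulo 2. The only input is the theorem of Sachs [Sa] that every embedding of $K_{4,4}$ contains two disjoint 4-cycles with odd linking number.

**Lemma 3.** *In an embedded complete digraph on 10 vertices, no symmetric bilinear form on the span of the rings agrees with $\mathrm{lk}$ on all pairs of disjoint switches.*

*Proof.* Suppose that $\beta$ is such a form, and extend it to a symmetric form on the space spanned by the edges. For each unordered pair of disjoint edges with $\beta(e,f)=1$, make one crossing change between $e$ and $f$. This adds $\beta(A,B)$ to the linking number of any two disjoint cycles $A,B$. So in the new embedding all pairs of disjoint switches have even linking number.

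Choose a $K_{4,4}$ with all edges directed from one side to the other, and two oddly linked 4-cycles in it. A 4-cycle with sources $a,a'$ and sinks $b,b'$ is the sum of the rings of $(a,b,b',z)$ and $(a',b,b',z)$, for any further vertex $z$. Use the two remaining vertices as $z$, one for each 4-cycle. By bilinearity, two disjoint switches are oddly linked. This is a contradiction. ∎

**Lemma 4.** *Take an embedded complete digraph on at least $10(j+1)$ vertices, and a bilinear form $\beta$ of rank at most $j$ on the span of its rings. A uniformly random ordered pair $(A,B)$ of disjoint switches satisfies $\mathrm{lk}(A,B)\ne\beta(A,B)$ with probability at least $(5040(j+1))^{-2}$.*

*Proof.* Take any $j+1$ disjoint blocks of 10 vertices, and consider the $5040(j+1)$ switches that lie within a block. Suppose that $\beta=\mathrm{lk}$ on all disjoint ordered pairs of these switches.

The alternating form $\sigma=\beta+\beta^T$ vanishes between different blocks, since $\mathrm{lk}$ is symmetric. By Lemma 3 it is nonzero on each block. So its rank is at least $2(j+1)$. But its rank is at most $2j$, a contradiction.

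Hence some pair has $\beta\ne\mathrm{lk}$. Now fill the positions in the blocks with uniformly random distinct vertices. Each of the at most $(5040(j+1))^2$ disjoint pairs is uniformly distributed, and the union bound gives the result. ∎

**Lemma 5.** *Let $m\ge4s$ and $\eta=(5040s)^{-2}$. Let $A_1,B_1,\dots,A_m,B_m$ be uniformly random disjoint switches in an embedded complete digraph on at least $8m$ vertices. Put $\Lambda=(\mathrm{lk}(A_i,B_j))$.*

*(a) Each $s\times s$ minor of $\Lambda$ is odd with probability at least $\eta^s$.*

*(b) The rank of $\Lambda$ over $\mathbb F_2$ is less than $s$ with probability at most $s(1-\eta)^{\lfloor m/2s\rfloor}$.*

*Proof.* Reveal the first $\lfloor m/2\rfloor$ pairs $(A_i,B_i)$ in order. Accept a pair if, with it included, the linking matrix of the accepted pairs is invertible over $\mathbb F_2$.

Suppose that $j<s$ pairs have been accepted, with index set $J$ and matrix $X$. By the Schur complement formula, the next pair $(A,B)$ is accepted exactly when
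$$\mathrm{lk}(A,B)\ne\big(\mathrm{lk}(A,B_i)\big)_{i\in J}^T\,X^{-1}\,\big(\mathrm{lk}(A_i,B)\big)_{i\in J}.$$
The right side is a bilinear form of rank at most $j$ on the cycles supported on the unrevealed vertices. At least $4m\ge10s$ vertices are unrevealed. By Lemma 4, the conditional probability of acceptance is at least $\eta$.

The first $s$ pairs are therefore all accepted with probability at least $\eta^s$. All $s\times s$ submatrices have the same distribution, so (a) follows.

For (b), divide the process into $s$ runs of $\lfloor m/2s\rfloor$ steps. If the rank is less than $s$, some run starts with fewer than $s$ accepted pairs and accepts none. ∎

## 4. Proof of Theorem A(1)

An integer matrix with huge entries can have large rank and yet be very close to a real matrix of rank one. For this reason we estimate a product of approximation numbers.

For a real $m\times m$ matrix, put
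$$\|\Lambda\|=\max_{y,z\in[-1,1]^m}y^T\Lambda z,\qquad \alpha_j(\Lambda)=\min_{\operatorname{rank}X\le j}\|\Lambda-X\|.$$

**Lemma 6.** *(a) If $\Lambda$ is an integer matrix and a proportion at least $\delta$ of its $s\times s$ minors are nonzero, then*
$$\prod_{j=0}^{s-1}\alpha_j(\Lambda)\ge\Big(\frac{\delta m^{3/2}}{2s^2}\Big)^s.$$

*(b) If $U,V\subset\mathbb R^m$ are subspaces of codimension at most $d$, there are $y\in U$ and $z\in V$, both in $[-1,1]^m$, with $y^T\Lambda z\ge\alpha_{2d}(\Lambda)/(d+1)^2$.*

*Proof.* (a) Let $E$ be any matrix. Choose random signs $y_i$ and then the best signs $z_j$. The Khintchine and Cauchy–Schwarz inequalities give
$$\|E\|\ge\sum_j\mathbb E\Big|\sum_iy_iE_{ij}\Big|\ge\frac12\sum_j\Big(\sum_iE_{ij}^2\Big)^{1/2}\ge\frac1{2\sqrt m}\sum_{i,j}|E_{ij}|.$$
So the mean absolute entry of $E$ is at most $2m^{-3/2}\|E\|$.

Write $\Lambda=X_j+E_j$ with $\operatorname{rank}X_j\le j$ and $\|E_j\|=\alpha_j$. Let $\sigma_0\ge\dots\ge\sigma_{s-1}$ be the singular values of a uniformly random $s\times s$ submatrix of $\Lambda$. Then $\sigma_j$ is at most the sum of the absolute entries of the corresponding submatrix of $E_j$. Hence $\mathbb E\sigma_j\le2s^2m^{-3/2}\alpha_j$.

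A nonzero minor has absolute value at least 1. By Hölder's inequality,
$$\delta\le\mathbb E\prod_j\sigma_j^{1/s}\le\prod_j(\mathbb E\sigma_j)^{1/s}\le2s^2m^{-3/2}\prod_j\alpha_j^{1/s}.$$

(b) Give $\mathbb R^m$ the maximum norm. Lift an Auerbach basis of $\mathbb R^m/U$ to unit vectors $z_i$, and let $\phi_i$ be the dual functionals, which have norm 1. Then $\Pi_Uy=y-\sum_i\phi_i(y)z_i$ is a projection onto $U$ of norm at most $d+1$. Define $\Pi_V$ likewise.

The matrix $\Lambda-\Pi_U^T\Lambda\Pi_V$ has rank at most $2d$. So $\|\Pi_U^T\Lambda\Pi_V\|\ge\alpha_{2d}(\Lambda)$. Project the vectors attaining this norm and divide each by $d+1$. ∎

*Proof of Theorem A(1).* Fix a diagram $D$ with $k$ chords and $w(D)\ne0$. Put $s=4k$ and $m=\lfloor(n-3r)/8k\rfloor$. Give each chord its own set of $8m$ vertices.

By Lemma 5(a), we can arrange each set into two groups of switches so that a proportion at least $\eta^s$ of the $s\times s$ minors of $\Lambda_\gamma$ are nonzero. Join the groups into a $(D,m)$-frame, using a spare triangle for any circle of $D$ that has no chord ends.

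The $\alpha_j$ are nonincreasing, so Lemma 6(a) gives, for each chord $\gamma$,
$$\prod_{i=0}^{k-1}\alpha_{4i}(\Lambda_\gamma)\ge\Big(\prod_{j=0}^{4k-1}\alpha_j(\Lambda_\gamma)\Big)^{1/4}\ge cm^{3k/2}.\tag{2}$$

Number the chords $\gamma_0,\dots,\gamma_{k-1}$ and consider $\prod_i\alpha_{4i}(\Lambda_{\gamma_i})$. The product of this quantity over the $k$ cyclic shifts of the numbering equals the product of the left sides of (2) over all chords. So for some numbering it is at least $cm^{3k/2}$.

Choose the vectors $y_{\gamma_i'},y_{\gamma_i''}\in[-1,1]^m$ in this order. Orthogonality to the $2i$ earlier vectors imposes at most $2i$ linear conditions on each of them. By Lemma 6(b) we can achieve $\lambda_{\gamma_i}\ge\alpha_{4i}(\Lambda_{\gamma_i})/(2k)^2$. We obtain an adapted family with
$$\prod_\gamma\lambda_\gamma\ge cm^{3k/2}.$$

Let $x^0=(\frac12,\dots,\frac12)$, and let the $2k$ variables $\xi_g=\pm\frac12$ be independent and uniform. The only monomial of degree at most $2k$ that is odd in every variable is $\prod_g\xi_g$. So by Lemma 2,
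$$\mathbb E\Big[P\Big(x^0+\sum_g\xi_gy_g\Big)\prod_g(2\xi_g)\Big]=4^{-k}w(D)\prod_\gamma\lambda_\gamma.$$
The argument of $P$ lies in the unit cube, where the multilinear polynomial $P$ is a convex combination of the values $v(L_x)$. Hence $|v(L_x)|\ge cn^{3k/2}$ for some $x$. ∎

## 5. Proof of Theorem A(2)

Place the vertices $1,\dots,n$ in order at generic points of a line, and draw the edges as semicircles above it. Edges $aa'$ and $bb'$ with $a<b<a'<b'$ cross once, and there are no other crossings.

Choose independent uniform signs $\varepsilon_{ab}$ for $a<b$. With both edges oriented from left to right, give this crossing the sign $\varepsilon_{ab}$. Thus a crossing sign depends only on the two left endpoints.

### 5.1 A discrepancy bound

The next lemma is a multilinear version of de la Vega's $O(n^{3/2})$ bound for rankings of a random tournament [V].

Fix $j,q\ge1$, and consider tuples $(a_1,b_1,\dots,a_j,b_j)\in[n]^{2j}$ with $a_i<b_i$. Given $\theta:[n]\to\mathbb R^q$, the *type* of a tuple is the pattern of relations $<,=,>$ among the $2jq$ coordinates of $\theta(a_1),\dots,\theta(b_j)$. For a set $\mathcal T$ of tuples, put
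$$X(\mathcal T)=\sum_{\mathcal T}\varepsilon_{a_1b_1}\cdots\varepsilon_{a_jb_j}.$$

**Lemma 7.** *The signs can be chosen so that, for all $j,q,\theta$ and all types $\tau$, the set $\mathcal T$ of tuples of type $\tau$ satisfies $|X(\mathcal T)|\le C_{j,q}n^{3j/2}$. The constants $C_{j,q}$ do not depend on $n$.*

*Proof.* It suffices to show that $\mathbb E\max_{\theta,\tau}|X(\mathcal T)|=O(n^{3j/2})$ for fixed $j,q$. Markov's inequality, with failure probabilities $2^{-j-q-1}$, then handles all $j,q$ at once.

A polynomial of degree at most $d$ in independent signs satisfies $\|X\|_p\le(p-1)^{d/2}\|X\|_2$ for $p\ge2$ [OD, Ch. 9]. Take $Q$ such polynomials with $L^2$ norms at most $\sigma$, and put $p=2+\log Q$. Then
$$\mathbb E\max|X|\le e\sigma(1+\log Q)^{d/2}.\tag{3}$$

*Tuples with a repeated pair $(a_i,b_i)$.* These contribute a polynomial of degree at most $j-2$. Its second moment is $O(n^{2j})$, because a product of $2j$ signs has nonzero mean only if it involves at most $j$ different pairs. The $qn$ coordinates of $\theta$ have $\exp(O(n\log n))$ order patterns. By (3), the expected maximum is $O(n^j(n\log n)^{(j-2)/2})=O(n^{3j/2})$.

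*Tuples with distinct pairs.* We use chaining. For $0\le l\le l^*=\lceil\log_2n\rceil$, sort the $qn$ coordinates of $\theta$ with multiplicity, and mark every $\lceil n2^{-l}\rceil$th value. This divides $\mathbb R$ into $O(2^l)$ cells, namely the marked points and the complementary open intervals. Each open interval contains fewer than $n2^{-l}$ coordinates.

Call a tuple *$l$-resolved* if no open interval contains coordinates from two different positions of the tuple. Only $O(2^{-l}n^{2j})$ tuples are not $l$-resolved, and every tuple is $l^*$-resolved.

Let $\mathcal T_l$ be the set of $l$-resolved tuples of type $\tau$ with distinct pairs, and put $\mathcal T_{-1}=\emptyset$. The set $\mathcal T_l$ is determined by $\tau$, the index of the cell containing each coordinate, and the order pattern within each vector $\theta(a)$. So there are only $\exp(O(n(l+1)))$ possible pairs $(\mathcal T_{l-1},\mathcal T_l)$.

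The sets $\mathcal T_{l-1}$ and $\mathcal T_l$ differ in $O(2^{-l}n^{2j})$ tuples, and each monomial comes from at most $j!$ tuples. Hence
$$\|X(\mathcal T_l)-X(\mathcal T_{l-1})\|_2=O(2^{-l/2}n^j).$$
Summing (3) over $l$ gives
$$\mathbb E\max|X(\mathcal T_{l^*})|\le C\sum_{l\ge0}2^{-l/2}n^j\big(n(l+1)\big)^{j/2}=O(n^{3j/2}).\qquad∎$$

Fix the embedding given by these signs.

### 5.2 Expanding the invariant

We use the combinatorial Kontsevich integral $Z$ of framed oriented tangles with bracketed endpoints. The following properties are standard [BN1, LM1, LM2, O].

* $Z$ respects composition and juxtaposition. In degree one, a crossing contributes half its sign times a chord, while cups, caps and changes of bracketing contribute nothing.
* $Z$ is group-like. Deleting a strand corresponds to setting to zero all diagrams that touch it.
* For a tangle of arcs indexed by $E$, let $\chi$ be the symmetrization isomorphism from Jacobi diagrams with legs coloured by $E$ to diagrams on the arcs. It averages over all orders of attaching the legs of colour $e$ to the arc $e$. Under $\chi^{-1}$, a group-like element becomes the exponential, for disjoint union, of a series of connected diagrams.
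* A link invariant of order at most $k$ equals $W\circ Z$ for some linear functional $W$ that vanishes in degrees above $k$.

Let $L$ be an $r$-component link in our embedding, with the blackboard framing. Its edge set $E$ has at most $n$ elements. Cut off a small cup at each vertex of $L$. This leaves a tangle $T$ with one arc for each edge. Bracket its endpoints so that the two endpoints at each vertex form an innermost pair.

Each cup contributes a fixed group-like series on one strand. Absorb this series into the beginning of the following arc, and call the result $Z'(T)$. It is still group-like and compatible with deleting arcs, and joining its arcs gives $Z(L)$. Thus
$$v(L)=W\big(\chi(\exp Y)\big),\qquad Y=\log\chi^{-1}Z'(T),$$
where $Y$ is a series of connected diagrams, and the arcs are joined before $W$ is applied.

The degree one part of $Y$ is
$$Y_1=\tfrac12\sum_{\{e,f\}\text{ crossing}}\operatorname{sign}(e,f)\,I_{ef},$$
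where $I_{ef}$ is a single edge with ends coloured $e$ and $f$.

Now let $2\le d\le k$. A connected diagram of degree $d$ with $u$ legs has $2d$ vertices and $3d-u$ edges, so $u\le d+1$. By the deletion property, the terms of $Y$ whose set of colours is exactly $S$ depend only on the bracketed subtangle formed by the arcs in $S$.

For $|S|\le k+1$ these subtangles come from a finite list independent of $n$, since arcs have no self-crossings and two arcs cross at most once. So the degree $d$ part of $Y$ is a combination of diagrams whose absolute coefficients sum to $O(n^{d+1})$.

We have $d+1\le3d/2$ for $d\ge2$. It follows that, for every $d\le k$, the degree $d$ part of $\exp(Y-Y_1)$ is a combination of diagrams whose absolute coefficients sum to $O(n^{3d/2})$.

Since $\exp Y=\exp(Y-Y_1)\exp Y_1$, it remains to prove
$$W\big(\chi(\Delta\sqcup Y_1^j)\big)=O(n^{3j/2})\tag{4}$$
uniformly over coloured diagrams $\Delta$ of degree $d\le k-j$.

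Number the edges consecutively along the first component of $L$, then along the second, and so on. For fixed $\Delta$, consider the number
$$W\big(\chi(\Delta\sqcup I_{e_1f_1}\sqcup\dots\sqcup I_{e_jf_j})\big).$$
It depends only on the order pattern of the edges $e_i,f_i$, the colours of $\Delta$, and the first edges of the components. It is bounded in terms of $v$, because it is an average of values of $W$ on diagrams of degree at most $k$. This proves (4) for $j=0$.

For $j\ge1$, put $o(e)=1$ if $L$ traverses $e$ from left to right, and $o(e)=-1$ otherwise. Crossing edges $e,f$ with left endpoints $a<b$ have $\operatorname{sign}(e,f)=o(e)o(f)\varepsilon_{ab}$. Let $\theta(a)$ list the following:

* the number $a$;
* for each of the at most two edges of $L$ with left endpoint $a$, its right endpoint, its number and its value of $o$, with zeros for a missing edge;
* the constant 0, the numbers of the colours of $\Delta$, and the numbers of the first edges of the components.

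There are at most $8+2k+r$ coordinates. Expand the left side of (4) and group the terms by the left endpoints $(a_1,b_1,\dots,a_j,b_j)$. Each group has at most $4^j$ terms. Its sum is $\prod_i\varepsilon_{a_ib_i}$ times a bounded function of the type of the tuple. The number of types is bounded, so Lemma 7 gives (4). This proves Theorem A(2). ∎

## 6. Almost every Hamiltonian cycle is knotted

We show that about $\frac12n^{1/25}$ finite type invariants have nearly independent parities. The idea of exchanging neighbouring entries of a random permutation to spread out an invariant was used for $a_2$ in [EHLN].

### 6.1 A sequence of additive invariants

A *star with $d$ leaves* is the chord diagram that consists of $d$ parallel chords and one central chord crossing all of them.

**Lemma 8.** *For each $k\ge2$ there is an integer-valued knot invariant $u_k$ of order at most $k$ with the following properties. Its weight system vanishes on connected sums of two nonempty chord diagrams, and it equals $-k$ on the star with $k-1$ leaves.*

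*Proof.* Let $\Gamma(K)\in\mathbb Z[t^{\pm1}]$ be the zeroth coefficient polynomial of the HOMFLYPT polynomial [LiM]. It is multiplicative under connected sum, it equals 1 on the unknot, and its value at $t=1$ is 1. It satisfies
$$\Gamma(K_+)=t\,\Gamma(K_-)+(1-t)\,t^{\mathrm{lk}(K',K'')}\Gamma(K')\Gamma(K''),\tag{5}$$
where $K'\cup K''$ is the oriented smoothing. Put $t=1+h$ and write $\Gamma=1+\sum_{i\ge1}g_ih^i$.

Extend $\Gamma$ to links by $\Gamma(L)=t^{\lambda}\prod_i\Gamma(L_i)$, where $\lambda$ is the total linking number. Then $\Gamma(L_+)-\Gamma(L_-)$ equals $h(\Gamma(L_-)-\Gamma(L_0))$ at a self-crossing with smoothing $L_0$, and $h\Gamma(L_-)$ at any other crossing. By induction, $\Gamma$ is divisible by $h^\ell$ on links with $\ell$ double points. So $g_i$ has order at most $i$.

Define $u_k$ by
$$\sum_ku_kh^k=\frac h\Gamma\,\frac{d\Gamma}{dh}.$$
Then $u_k$ is $kg_k$ plus an integer combination of products $g_{i_1}\cdots g_{i_p}$ with $p\ge2$ and $i_1+\dots+i_p=k$. So it is integer-valued and has order at most $k$. It is additive under connected sum, and therefore vanishes on the connected sum of two singular knots that each have a double point.

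Let $T_j$ be the twist knot drawn with a clasp of two positive crossings and a twist of $2j$ positive crossings between oppositely oriented strands. Thus $T_0$ is the unknot and $T_1$ is the positive trefoil. Smoothing a twist crossing gives a positive Hopf link. By (5), $\Gamma(T_j)=t\Gamma(T_{j-1})+(1-t)t$, and so
$$\Gamma(T_j)=t+(1-t)t^j=1-\sum_{i\ge2}\binom j{i-1}h^i.$$
Hence $u_k(T_j)$ is $-k\binom j{k-1}$ plus a polynomial in $j$ of degree at most $k-2$.

In $T_{k-1}$, make one clasp crossing and every second twist crossing singular. The chord diagram is the star with $k-1$ leaves. Resolving the clasp negatively gives the unknot. Resolving it positively gives $T_j$, where $j$ is the number of positive resolutions in the twist. The weight is therefore the $(k-1)$st difference of $j\mapsto u_k(T_j)$, which is $-k$. ∎

### 6.2 Bias of polynomials over $\mathbb F_2$

Let $\mathcal A=\mathbb F_2[\xi_1,\dots,\xi_q]/(\xi_1^2,\dots,\xi_q^2)$. For a homogeneous $F\in\mathcal A$ of positive degree, let $\rho(F)$ be the rank of multiplication by $F$, divided by $2^q$. Unused variables do not affect $\rho$.

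The next lemma is a dimension count in the style of Smolensky [Sm]. Exponential correlation bounds in high degree for sums over disjoint blocks were recently obtained, for the majority function, in [CHLLTV].

**Lemma 9.** *Let $Q:\mathbb F_2^q\to\mathbb F_2$ be a multilinear polynomial of degree at most $d$, where $d\ge1$. Suppose its degree $d$ part is $F=F_1+\dots+F_R$, where the $F_i$ involve disjoint sets of variables. Then*
$$|\mathbb E(-1)^Q|\le\prod_i\big(1-2\rho(F_i)\big).$$

*Proof.* Choose $2^q\rho(F)$ monomials $\mu$ such that the products $F\mu$ are linearly independent in $\mathcal A$. The functions $Q\mu$ are then linearly independent. Indeed, suppose they satisfy a relation in which the largest degree of a $\mu$ is $e$. After multilinear reduction, its part of degree $d+e$ is a nontrivial relation among the $F\mu$ in $\mathcal A$.

These functions are supported on $\{Q=1\}$, so $\Pr(Q=1)\ge\rho(F)$. The same argument applies to $Q+1$. Hence $|\mathbb E(-1)^Q|\le1-2\rho(F)$.

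We have $F^2=0$ in $\mathcal A$, so multiplication by $F$ is a differential. Its homology has dimension $2^q(1-2\rho(F))$. This differential vector space is the tensor product of those defined by the $F_i$ on their own variables, with the zero differential on any unused variables. The Künneth formula gives $1-2\rho(F)=\prod_i(1-2\rho(F_i))$. ∎

Write $e_d$ for the elementary symmetric polynomial of degree $d$.

**Lemma 10.** *Let $\kappa$ be an integer, let $M=2\kappa^2$, and let $d$ be even with $2\le d\le\kappa$. Let $p_0,\dots,p_M$ be products of disjoint pairs of variables. Then*
$$\rho\big(p_0\,e_d(p_1,\dots,p_M)\big)\ge c\kappa^{-3}$$
*for an absolute constant $c>0$.*

*Proof.* First consider $e_d(z_1,\dots,z_\tau)$ in $\mathbb F_2[z]/(z_i^2)$, where $\tau=2l+d$ and $\kappa^2\le\tau\le2\kappa^2$. For $l$ disjoint pairs of indices, put $f=\prod_{i=1}^l(z_{a_i}+z_{b_i})$.

Both $z_{a_i}+z_{b_i}$ and $z_{a_i}z_{b_i}$ annihilate $f$. So $e_df$ is $f$ times the product of the $d$ unpaired variables. This is also the image of $f$ under the linear bijection that replaces each monomial by its complementary monomial. Hence multiplication by $e_d$ is injective on the span of all such $f$.

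Suppose that $b_1<\dots<b_l$ satisfy $b_i\ge2i$. We can choose distinct partners $a_i<b_i$ outside this set. Then $z_{b_1}\cdots z_{b_l}$ is the unique monomial of $f$ with the largest sum of indices. So different sets $\{b_i\}$ give linearly independent elements $f$. By the ballot theorem, the number of these sets is
$$\binom\tau l-\binom\tau{l-1}=\frac{d+1}{\tau-l+1}\binom\tau l\ge c\,2^\tau\tau^{-3/2},$$
where we used $d\le\sqrt\tau$. Thus $\rho(e_d(z_1,\dots,z_\tau))\ge c\kappa^{-3}$.

For $p=\xi\xi'$, the algebra in the variables $\xi,\xi'$ splits under multiplication by $p$ as $\langle1,p\rangle\oplus\langle\xi\rangle\oplus\langle\xi'\rangle$. On the last two summands $p$ acts as zero. Taking tensor products shows that $\rho(e_d(p_1,\dots,p_M))$ is the mean of $\rho(e_d(z_1,\dots,z_\tau))$ for $\tau\sim\mathrm{Bin}(M,\frac12)$.

By the symmetry $\tau\mapsto M-\tau$, the probability that $\tau$ is even and at least $M/2$ is at least $1/4$. Finally, the factor $p_0$ multiplies $\rho$ by $1/4$. ∎

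### 6.3 The remaining proofs

Call a frame with $N$ chords *good* if every $\Lambda_\gamma$ has rank at least $4N$ over $\mathbb F_2$. A good frame has an adapted family over $\mathbb F_2$ with every $\lambda_\gamma=1$.

To see this, choose the vectors chord by chord. The earlier choices restrict each of the two new vectors to a subspace of codimension at most $2(N-1)$. On these subspaces $\Lambda_\gamma$ still has positive rank.

*Proof of Theorem B.* We may assume that $n$ is large. Put
$$\kappa=\lfloor n^{1/25}\rfloor,\quad M=2\kappa^2,\quad R=\kappa^4,\quad N=R(M+1),\quad s=4N,\quad m=\lfloor n/8N\rfloor.$$
Then $s\le12\kappa^6$ and $m\ge c\kappa^{19}$. Let $D$ be a connected sum of $R$ stars, each with $M$ leaves, placed on disjoint arcs of the circle.

A uniformly random ordering of the vertices gives a uniformly random directed Hamiltonian cycle. Divide its first $8Nm$ positions into switches and groups to obtain a $(D,m)$-frame. By Lemma 5(b), the probability that the frame is not good is at most
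$$Ns\exp(-cm/s^3)\le Ce^{-c\kappa}.\tag{6}$$

Choose the switching vector $x$ uniformly and independently of the ordering. Switching only permutes positions, so $L_x$ is again a uniformly random Hamiltonian cycle. It therefore suffices to fix a good frame and bound the probability over $x$ that $L_x$ has type $K$.

Fix an adapted family with every $\lambda_\gamma=1$. Write $x=x^0+\sum_g\xi_gy_g$ over $\mathbb F_2$, with $x^0$ and $\xi$ independent and uniform, and condition on $x^0$.

Let $J$ be the set of odd integers in $[3,\kappa]$. For nonempty $I\subset J$, put
$$Q_I(\xi)=\sum_{i\in I}\big(u_i(L_x)-u_i(K)\big)\bmod2,$$
and let $k=\max I$. By Lemma 2, $Q_I$ has degree at most $2k$, and only $u_k$ contributes in that degree. Terms that are not squarefree drop in degree under multilinear reduction.

A subdiagram of $D$ with $k$ chords is either a star with $k-1$ leaves or a connected sum of two nonempty diagrams. Since $k$ is odd, Lemmas 2 and 8 show that the degree $2k$ part of $Q_I$ is
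$$\sum_{j=1}^Rp_{j0}\,e_{k-1}(p_{j1},\dots,p_{jM}).$$
Here $p_{j0}$ is the product $\xi_{\gamma'}\xi_{\gamma''}$ for the central chord of the $j$th star, and $p_{j1},\dots,p_{jM}$ are the products for its leaves. By Lemmas 9 and 10,
$$|\mathbb E(-1)^{Q_I}|\le(1-c\kappa^{-3})^R\le e^{-c\kappa}.$$

If $L_x$ has type $K$, then $u_i(L_x)\equiv u_i(K)\pmod2$ for every $i\in J$. The probability of these congruences is
$$2^{-|J|}\Big(1+\sum_{\emptyset\ne I\subset J}\mathbb E(-1)^{Q_I}\Big)\le2^{-|J|}+e^{-c\kappa}.$$
Since $|J|=\lfloor(\kappa-1)/2\rfloor$, this bound and (6) prove the theorem. ∎

*Proof of Corollary C.* Almost surely the points span a straight-line embedding of $K_n$. By exchangeability, visiting them in an independent uniformly random order does not change the distribution of the polygon. Condition on the points and apply Theorem B.

A random grid diagram is given by points $(\pi(i),\sigma(i))$, where $\pi,\sigma$ are independent uniform permutations. Each point is joined to the next, cyclically, by a horizontal segment followed by a vertical segment. Vertical segments pass over horizontal ones.

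Condition on the set of points. Their order is then uniform. Draw the connecting arc for every ordered pair of points, with the interior of its vertical segment raised above the plane. Every directed Hamiltonian cycle is then a simple closed curve. A small generic perturbation embeds the whole complete digraph without changing these finitely many knot types. Now apply the digraph form of Theorem B proved above. ∎

*Proof of Theorem D.* Assume $r\ge2$ and put $R=\binom r2$. Let $D$ have $R$ chords between each two of its $r$ circles. For large $n$, Lemma 5(b) gives a good frame. Fix an adapted family with every $\lambda_\gamma=1$, and let $x=\sum_g\xi_gy_g$ with $\xi$ uniform.

By Lemma 2, any nonempty sum modulo 2 of the $R$ pairwise linking numbers of $L_x$ is quadratic in $\xi$. Its quadratic part is a sum of at least $R$ products of disjoint pairs of variables. Each product has $\rho=1/4$, so by Lemma 9 the sum has bias at most $2^{-R}$.

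By Fourier inversion, each of the $2^R$ parity patterns has probability at least
$$2^{-R}\big(1-(2^R-1)2^{-R}\big)>0.\qquad∎$$

## References

[BBFHL] P. Blain, G. Bowlin, J. Foisy, J. Hendricks, J. LaCombe, Knotted Hamiltonian cycles in spatial embeddings of complete graphs, *New York J. Math.* 13 (2007); corrigendum by J. Foisy (2008).

[BN1] D. Bar-Natan, On the Vassiliev knot invariants, *Topology* 34 (1995).

[BN2] D. Bar-Natan, Bracelets and the Goussarov filtration of the space of knots, *Geom. Topol. Monogr.* 4 (2002).

[CG] J. H. Conway, C. McA. Gordon, Knots and links in spatial graphs, *J. Graph Theory* 7 (1983).

[CHLLTV] E. Chattopadhyay, P. Hatami, C. H. Lee, S. Lovett, A. Tal, E. Viola, Exponential correlation bounds for polynomials, arXiv:2609.28839.

[DPS] Y. Diao, N. Pippenger, D. W. Sumners, On random knots, *J. Knot Theory Ramifications* 3 (1994).

[EHLN] C. Even-Zohar, J. Hass, N. Linial, T. Nowik, The distribution of knots in the Petaluma model, *Algebr. Geom. Topol.* 18 (2018).

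[F] E. Flapan, Intrinsic knotting and linking of complete graphs, *Algebr. Geom. Topol.* 2 (2002).

[FMN] E. Flapan, B. Mellor, R. Naimi, Intrinsic linking and knotting are arbitrarily complex, *Fund. Math.* 201 (2008).

[G] M. Goussarov, Interdependent modifications of links and invariants of finite degree, *Topology* 37 (1998).

[H] Y. Hirano, Improved lower bound for the number of knotted Hamiltonian cycles in spatial embeddings of complete graphs, *J. Knot Theory Ramifications* 19 (2010).

[LiM] W. B. R. Lickorish, K. Millett, A polynomial invariant of oriented links, *Topology* 26 (1987).

[LM1] T. Q. T. Le, J. Murakami, The universal Vassiliev–Kontsevich invariant for framed oriented links, *Compositio Math.* 102 (1996).

[LM2] T. Q. T. Le, J. Murakami, Parallel version of the universal Vassiliev–Kontsevich invariant, *J. Pure Appl. Algebra* 121 (1997).

[M] K. Millett, Monte Carlo explorations of polygonal knot spaces, in *Knots in Hellas '98*, World Scientific, 2000.

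[MN1] H. Morishita, R. Nikkuni, Generalizations of the Conway–Gordon theorems and intrinsic knotting on complete graphs, arXiv:1807.02805.

[MN2] H. Morishita, R. Nikkuni, Generalization of the Conway–Gordon theorem and intrinsic linking on complete graphs, *Ann. Comb.* 25 (2021).

[O] T. Ohtsuki, *Quantum Invariants*, World Scientific, 2002.

[OD] R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.

[Sa] H. Sachs, On spatial representations of finite graphs, in *Finite and Infinite Sets*, North-Holland, 1984.

[Sm] R. Smolensky, Algebraic methods in the theory of lower bounds for Boolean circuit complexity, *Proc. STOC* (1987).

[ST] M. Shirai, K. Taniyama, A large complete graph in a space contains a link with large link invariant, *J. Knot Theory Ramifications* 12 (2003).

[SW] D. W. Sumners, S. G. Whittington, Knots in self-avoiding walks, *J. Phys. A* 21 (1988).

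[TY] K. Taniyama, A. Yasuhara, Realization of knots and links in a spatial graph, *Topology Appl.* 112 (2001).

[V] W. Fernandez de la Vega, On the maximum cardinality of a consistent set of arcs in a random tournament, *J. Combin. Theory Ser. B* 35 (1983).

[W] S. Witte, Ph.D. thesis, University of California, Davis, 2019.
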